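\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}

\newcommand{\E}[1]{\mathbf{E}\left[#1\right]}
\renewcommand{\Pr}{\mathbf{Pr}}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\e}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tg}{\tilde g}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dep}{dep}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}

\title{Minimum-cost matching in a regular graph with random costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give the edges of a graph $G$ independent exponential costs of mean one, and let $C(G)$ be the least cost of a perfect matching. We prove that $\E{C(G)}=(1+o(1))\frac{\pi^2n}{12d}$ as $d\to\infty$, uniformly over all $d$-regular graphs on $n$ vertices in which at least $d$ edges leave every vertex set of odd size. Every regular bipartite graph qualifies, so this proves a conjecture of Frieze and Johansson, with no assumption of expansion or connectivity. We also show that deviations by a constant factor have probability exponentially small in $n$. As a consequence, the estimates $\frac{\pi^2}{6p}$ for $G_{n,n,p}$ and $\frac{\pi^2}{12p}$ for $G_{n,p}$, previously known for $np\gg(\log n)^2$, hold right down to the threshold for the existence of a perfect matching.
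\end{abstract}

\section{Introduction}
A basic question about optimization problems with independent random costs is how far the optimal value depends on the graph that carries the costs. In this paper graphs are finite and simple, each edge receives an independent exponential cost of mean one, and $C(G)$ is the minimum total cost of a perfect matching of $G$.

For spanning trees the question has a good answer. Frieze \cite{F85} found the limit $\zeta(3)$ for the complete graph. Beveridge, Frieze and McDiarmid \cite{BFM} then obtained the asymptotic value $\zeta(3)n/d$ for all $d$-regular graphs on $n$ vertices with large degree and a modest amount of expansion.

Most of what is known about perfect matchings concerns complete graphs. After constant upper bounds by Walkup \cite{Wal} and Karp \cite{Karp}, Aldous \cite{A92,A01} confirmed the prediction of M\'ezard and Parisi \cite{MP} that
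\begin{equation}\label{aldous}
\lim_{n\to\infty}\E{C(K_{n,n})}=\frac{\pi^2}{6}.
\end{equation}
The exact expectation was established by Linusson and W\"astlund \cite{LW} and by Nair, Prabhakar and Sharma \cite{NPS}. For recent work on the distribution see W\"astlund \cite{W26} and Mordant \cite{Mor}. The limit for $K_n$ is $\pi^2/12$, see W\"astlund \cite{W08}. There is also a developing theory of maximum-weight matchings in sparse graphs that have a local limit, see Enriquez, Liu, M\'enard and Perchet \cite{ELMP1,ELMP2} and Lam and Sen \cite{LS}.

For an arbitrary $d$-regular bipartite graph on $2N$ vertices, the inequality of Dyer, Frieze and McDiarmid \cite{DFM} gives $\E{C(G)}\le 2N/d$. Frieze and Johansson \cite{FJ} found the sharp constants for the binomial random graphs $G_{n,n,p}$ and $G_{n,p}$. They showed that if $np\gg(\log n)^2$ then the expected costs are asymptotic to $\pi^2/(6p)$ and $\pi^2/(12p)$. They also made the following conjecture, allowing that mild restrictions might be needed.

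\begin{conjecture}[\cite{FJ}]\label{conj}
If $G$ is a $d$-regular bipartite graph on $2N$ vertices and $d\to\infty$, then
$$\E{C(G)}=(1+o(1))\frac{\pi^2N}{6d}.$$
\end{conjecture}

Frieze \cite{F20} proved this estimate for dense pseudo-random regular bipartite graphs to which random edges have been added. It is also stated in \cite[Section 1.3]{F20} that Conjecture \ref{conj} is false, and the conjecture is reformulated there for graphs whose connectivity tends to infinity. The example offered is a ring of $N/d$ copies of $K_{d,d}-e$, which is said to raise the constant $\pi^2/6$ by $1/2$.

That ring is not a counterexample, because each copy can be matched internally. Indeed, the optimal matching of $K_{d,d}$ contains $e$ with probability $1/d$. When it does, switching along a $4$-cycle avoids $e$, at an extra cost of at most twice the largest edge cost. The Cauchy--Schwarz inequality therefore gives $\E{C(K_{d,d}-e)}\le\E{C(K_{d,d})}+O(d^{-1/2}\log d)$, and the ring has expected cost at most $(\pi^2/6+o(1))N/d$.

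We prove Conjecture \ref{conj} without any restriction, together with its non-bipartite analogue. Let $\delta(S)$ be the set of edges with exactly one end in $S$. Following Seymour \cite{Sey}, call a $d$-regular graph a {\em $d$-graph} if $|\delta(S)|\ge d$ for every vertex set $S$ of odd size. By Edmonds' theorem \cite{Edm}, this says that the constant vector $1/d$ is a convex combination of perfect matchings.

\begin{theorem}\label{th1}
If $G$ is a $d$-graph on $n$ vertices then
$$\E{C(G)}=(1+o(1))\frac{\pi^2n}{12d},$$
where the $o(1)$ term tends to zero as $d\to\infty$, uniformly in $n$ and $G$. In particular, Conjecture \ref{conj} is true.
\end{theorem}

A $d$-regular bipartite graph with sides $V_1,V_2$ is a $d$-graph, since $|\delta(S)|\ge d\,\bigl||S\cap V_1|-|S\cap V_2|\bigr|$. Thus the expected cost for the $d$-dimensional hypercube is $(1+o(1))\pi^22^d/(12d)$. Since $|\delta(S)|\equiv d|S|\pmod 2$, every $(d-1)$-edge-connected $d$-regular graph of even order is also a $d$-graph. By \cite{CFR} this covers almost all $d$-regular graphs of even order $n$ when $d\to\infty$ and $d=o(n)$. Both of these cases were raised in \cite{FJ}. Section \ref{final} shows that the condition on odd sets cannot be replaced by the mere existence of a perfect matching.

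Theorem \ref{th1} lets us remove the density assumption from the results of \cite{FJ}.

\begin{theorem}\label{th2}
Let $G=G_{n,n,p}$ and $\xi=\pi^2/6$, or let $G=G_{n,p}$ with $n$ even and $\xi=\pi^2/12$. If $np\to\infty$ then w.h.p.\ either $G$ has no perfect matching or
$$\E{C(G)\mid G}=(1+o(1))\frac{\xi}{p}.$$
In particular, this estimate holds w.h.p.\ whenever $np-\log n\to\infty$.
\end{theorem}

Here w.h.p.\ means with probability tending to one as $n\to\infty$. By the theorems of Erd\H{o}s and R\'enyi \cite{ER64,ER66}, $np-\log n\to\infty$ is exactly the range in which these graphs have a perfect matching w.h.p.

The proofs also give concentration.

\begin{theorem}\label{th3}
For every $\e>0$ there are $c,d_0>0$ for which the following hold.
\begin{itemize}
\item[(a)] Every $d$-graph $G$ on $n$ vertices with $d\ge d_0$ satisfies
$$\Pr\left(\left|C(G)-\frac{\pi^2n}{12d}\right|\ge\frac{\e n}{d}\right)\le e^{-cn}.$$
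\item[(b)] Let $G$ and $\xi$ be as in Theorem \ref{th2}. If $np-\log n\to\infty$ then $pC(G)\to\xi$ in probability. If $np/\log n\to\infty$ then w.h.p.\ $\Pr(|pC(G)-\xi|\ge\e\mid G)\le e^{-cn}$.
\end{itemize}
\end{theorem}

The exponent in (a) has the correct order, since with probability $e^{-Kn}$ every edge at a given vertex costs at least $Kn/d$.

\section{Proof of Theorem \ref{th1}}\label{sec1}
Let $G=(V,E)$ be a $d$-graph on $n>d$ vertices. In this section $d$ is large, and asymptotic notation refers to $d\to\infty$, uniformly in $G$, with parameters such as $\e$ and $\theta$ held fixed. An event holds {\em with very high probability} (w.v.h.p.) if it fails with probability at most $e^{-cn}$ for all $d\ge d_0$, where $c,d_0>0$ depend only on the fixed parameters.

Let the {\em weight} $w(e)$ be $d$ times the cost of $e$, and let $W=dC(G)$. For a vector $x$ indexed by edges, write $x(v)=\sum_{e\ni v}x_e$ for a vertex $v$ and $x(Z)=\sum_{e\in Z}x_e$ for a set of edges $Z$. Given $\theta\ge10$, let $H=\set{e:w(e)\le2\theta}$, which we regard as a weighted graph on $V$. Put
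$$\Phi(x)=\sum_{e\in H}w(e)x_e+\theta\sum_{v\in V}|1-x(v)|,\qquad \Phi^*=\min_{x\in[0,1]^H}\Phi(x).$$
Restricting an optimal perfect matching to $H$ shows that $\Phi^*\le W$. We will prove two lemmas.

\begin{lemma}\label{lower}
For each fixed $\theta\ge10$ there is a constant $\phi_\theta\le\pi^2/12$ such that $\E{\Phi^*}=(\phi_\theta+o(1))n$. For fixed $\e>0$ we have $\Phi^*\ge(\phi_\theta-\e)n$ w.v.h.p.
\end{lemma}

\begin{lemma}\label{upper}
For each $\e>0$ there is $\theta\ge10$ such that $W\le(\phi_\theta+\e)n$ w.v.h.p.
\end{lemma}

Comparison with a fixed perfect matching gives $\E{W^2}\le n^4$. So an event of probability $e^{-cn}$ contributes $o(1)$ to $\E{W}$. Applying Lemma \ref{upper} to $K_{d,d}$ and using \eqref{aldous}, we see that the $\theta$ of that lemma satisfies $\phi_\theta\ge\pi^2/12-\e$. It follows that for all $d$-graphs,
\begin{equation}\label{both}
\left(\frac{\pi^2}{12}-2\e\right)n\le\Phi^*\le W\le\left(\frac{\pi^2}{12}+\e\right)n\qquad\text{w.v.h.p.}
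\end{equation}
Theorem \ref{th1} follows on taking expectations.

\subsection{Outline of the proof}
The relaxed problem is a fractional form of W\"astlund's diluted matching problem \cite{W12}. It can be solved approximately by a local rule, and $H$ has the same local limit for every regular graph of large degree. This gives Lemma \ref{lower}. It also gives a cheap, almost perfect fractional matching $X$ whose mean is nearly constant on the edges (Lemma \ref{local}). This part is in the spirit of Aldous \cite{A92} and of local approximation algorithms such as those in \cite{KMW,NO}.

The usual next step is to complete the matching along short augmenting paths, but this requires expansion. We bound the dual linear program instead. An optimal dual solution gives a function $g\le w$ on the edges with $W\le\frac1d\sum_eg(e)$. Averaging the dual against a fixed fractional solution in this way is the idea of Karp \cite{Karp} and of Dyer, Frieze and McDiarmid \cite{DFM}. If we could replace $1/d$ by $X_e$ in this sum then we would have $W\le\sum_eX_ew(e)$, as required. The difficulty is that $g$ and $X$ depend on the same weights.

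To overcome this we attach each vertex to a neighbor in a set of only $n/\sqrt d$ vertices. After an adjustment for odd sets, $g$ splits into vertex terms, against which any almost perfect fractional matching has nearly the same sum, and a term that has few parameters. The second term has only $e^{o(n)}$ possible level sets (Lemma \ref{count}), so after truncation a union bound applies. Cutting off very negative values of $g$ works in our favor, and very positive values contribute little (Lemma \ref{tail}).

\subsection{Proof details}
We begin with a standard martingale estimate.

\begin{lemma}\label{conc}
Fix $\theta,\Lambda,\eta>0$. Let $\Psi$ be a function of the weighted graph $H$ that changes by at most $\Lambda$ when one weight $w(e)$, $e\in E$, is changed. Then $|\Psi-\E{\Psi}|\le\eta n$ w.v.h.p., uniformly in $\Psi$.
\end{lemma}
\begin{proof}
Expose the $nd/2$ weights one at a time. Given the past, the martingale difference at $e$ is a function of $w(e)$ that oscillates by at most $\Lambda$ and is constant on $\set{w(e)>2\theta}$. So it has absolute value at most $\Lambda$ and conditional variance at most $2\theta\Lambda^2/d$. Since $e^x\le1+x+x^2$ for $|x|\le1$, we get
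$$\E{e^{s(\Psi-\E{\Psi})}}\le e^{s^2\theta\Lambda^2n}\qquad\text{for }|s|\le1/\Lambda.$$
Now apply Markov's inequality, with $|s|$ a small constant.
\end{proof}

Let $H[v,r]$ be the weighted subgraph of $H$ induced by the vertices within $H$-distance $r$ of $v$. For $e\in H$ define $H[e,r]$ in the same way, measuring distance from the nearer end of $e$. Let $\mathcal T_r$ consist of generations $0,\dots,r$ of a Galton--Watson tree with Poisson$(2\theta)$ offspring and independent uniform $[0,2\theta]$ edge weights. For fixed $r$ we have the following, up to rooted isomorphism and uniformly in $G$, $v$ and $e$.
\begin{itemize}
\item[($*$)] $H[v,r]$ converges in total variation to $\mathcal T_r$. Conditional on $e\in H$, the graph $H[e,r]$ converges in total variation to two independent copies of $\mathcal T_r$ whose roots are joined by an edge of independent uniform $[0,2\theta]$ weight.
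\end{itemize}
To see this, explore $H$ breadth first, exposing only the edges to undiscovered vertices. While at most $d^{1/3}$ vertices have been found, the number of children of the current vertex is binomial with parameters $d-O(d^{1/3})$ and $1-e^{-2\theta/d}$. The density of $w(e)$ given $e\in H$ tends uniformly to $1/(2\theta)$. The probability that a further edge of $H$ joins two discovered vertices is $O(d^{-1/3})$. As $\mathcal T_r$ is almost surely finite, ($*$) follows.

\begin{proof}[Proof of Lemma \ref{lower}]
Fix a positive integer $T$. We run the projected subgradient method for the convex function $\Phi$, starting from $x^0=0$, with step size $s=1/(4\theta\sqrt T)$. For $e=uv\in H$ let
$$\gamma^i_e=w(e)+\theta\sgn(x^i(u)-1)+\theta\sgn(x^i(v)-1),$$
and let $x^{i+1}_e$ be the point of $[0,1]$ nearest to $x^i_e-s\gamma^i_e$. Then $\gamma^i$ is a subgradient at $x^i$ and $|\gamma^i_e|\le4\theta$. So if $x^*$ is a minimizer,
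$$\|x^{i+1}-x^*\|_2^2\le\|x^i-x^*\|_2^2-2s(\Phi(x^i)-\Phi^*)+16s^2\theta^2|H|.$$
Sum over $0\le i<T$ and put $\bar x=\frac1T\sum_{i<T}x^i$. Convexity gives $\Phi(\bar x)-\Phi^*\le4\theta|H|/\sqrt T$. Since $\E{|H|}\le\theta n$,
\begin{equation}\label{grad}
0\le\E{\Phi(\bar x)}-\E{\Phi^*}\le\frac{4\theta^2n}{\sqrt T}.
\end{equation}

By induction, $x^i_e$ is a function of the isomorphism type of $H[e,i]$. Thus $\Phi(\bar x)$ is the sum over $v$ of
$$\frac12\sum_{e\in H:\,e\ni v}w(e)\bar x_e+\theta|1-\bar x(v)|,$$
and this is a function of $H[v,T]$. It is at most $2\theta(1+\deg_H(v))$, which has bounded second moment. So ($*$) shows that $\E{\Phi(\bar x)}/n$ converges to a constant depending only on $\theta$ and $T$.

By \eqref{grad}, the limit points of $\E{\Phi^*}/n$, along all sequences of graphs with $d\to\infty$, lie in one interval of length $4\theta^2/\sqrt T$. As $T$ is arbitrary there is just one limit point, $\phi_\theta$. Taking $G=K_{d,d}$ and using $\Phi^*\le W$ and \eqref{aldous} gives $\phi_\theta\le\pi^2/12$.

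Finally, deleting an edge from $H$ increases $\Phi^*$ by an amount in $[0,2\theta]$. So Lemma \ref{conc} applies to $\Phi^*$.
\end{proof}

Let $E(S)$ denote the set of edges with both ends in $S$.

\begin{lemma}\label{local}
Fix $\theta\ge10$. For large $d$ there is a vector $X\in[0,1]^E$, determined by the weighted graph $H$ and vanishing outside $H$, such that
\begin{itemize}
\item[(a)] $X(v)\le1$ for all $v$, and $2X(E(S))\le(1+1/\theta)(|S|-1)$ for all $S$ of odd size;
\item[(b)] $\E{X_e}\ge(1-4/\theta)/d$ for all $e\in E$;
\item[(c)] $\E{\sum_ew(e)X_e}\le(\phi_\theta+2/\theta)n$;
\item[(d)] changing one weight changes at most $\Lambda=\Lambda(\theta)$ coordinates of $X$.
\end{itemize}
\end{lemma}
\begin{proof}
Take $T=\lceil16\theta^6\rceil$ in the previous proof. Then
\begin{equation}\label{xbar}
\E{\Phi(\bar x)}\le(\phi_\theta+1/\theta+o(1))n\le n.
\end{equation}
For $e=uv\in H$ let $\hat x_e=\bar x_e/\max\set{1,\bar x(u),\bar x(v)}$. This is a function of $H[e,T]$, and $\hat x(v)\le1$ for every $v$. Also $\bar x(H)-\hat x(H)\le\sum_v(\bar x(v)-1)^+$, and so
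\begin{equation}\label{xhat}
n-2\hat x(H)\le\sum_v|1-\bar x(v)|\le\Phi(\bar x)/\theta.
\end{equation}
Call $e\in H$ {\em good} if $H[e,T]$ is a tree and all its vertices have degree at most $\Delta$ in $H$. By ($*$) we can choose $\Delta=\Delta(\theta)$ so that for large $d$ the expected number of edges of $H$ that are not good is at most $n/\theta$. Let $X_e=\hat x_e$ if $e$ is good and $X_e=0$ otherwise. Then (c) follows from \eqref{xbar}.

For (a), note that the support of $X$ has no cycle of length at most $T$. If $|S|\le T$ is odd then the support induces a forest on $S$, and this forest has a vertex cover of size at most $(|S|-1)/2$. If $|S|>T$ then $2X(E(S))\le|S|\le(1+1/T)(|S|-1)$.

For (b), note that $X_e$ is a function of $H[e,T+1]$ when $e\in H$. So by ($*$), $d\,\E{X_e}$ tends to a constant $\kappa$, uniformly in $e$. By \eqref{xbar} and \eqref{xhat} we have $\E{n-2X(E)}\le3n/\theta$. Hence $\kappa\ge1-3/\theta$.

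For (d), suppose that changing $w(e_0)$ changes $X_e$. Then $e$ is good in at least one of the two configurations, and in that configuration $H[e,T]$ contains an end of $e_0$. So $e$ can be reached from an end of $e_0$ by a path of length at most $T$ whose vertices all have degree at most $\Delta$. There are at most $4(T+1)\Delta^{T+1}$ such edges $e$.
\end{proof}

\subsection{Dual solutions}
A family of sets is {\em laminar} if any two of its members are nested or disjoint. Consider real numbers $y_v$, $v\in V$, a laminar family $\cL$ of subsets of $V$, and numbers $z_S>0$, $S\in\cL$. Put
\begin{equation}\label{tree}
\rho(u,v)=\sum_{S\in\cL}z_S|\one_S(u)-\one_S(v)|,\qquad g(u,v)=y_u+y_v+\rho(u,v).
\end{equation}
Note that $\rho$ satisfies the triangle inequality. We call $(y,\cL,z)$ a {\em dual solution} if every member of $\cL$ has odd size at least three, if $g(e)\le w(e)$ for every edge $e$, and if the {\em value} $\sum_vy_v+\sum_Sz_S$ is non-negative. The duality theorem of Edmonds \cite{Edm} (see also \cite[Chapter 5]{CCPS}) says that there is a dual solution of value $W$. As $w\ge0$, multiplying a dual solution by a number in $(0,1)$ gives another one.

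For $Z\subseteq E$ and a function $f$ on $E$ write
$$\mu(Z)=\frac{|Z|}{d},\qquad \av{f}=\frac1d\sum_{e\in E}f(e).$$
Thus $\mu(E)=n/2$. Fix a dual solution and let $A=\av{g^+}$. We have $\av g=\sum_vy_v+\sum_Sz_S\mu(\delta(S))$, and $\mu(\delta(S))\ge1$ for $S\in\cL$ because $G$ is a $d$-graph. As the value is non-negative,
\begin{equation}\label{slack}
\av{|g|}\le2A,\qquad \sum_{S\in\cL}z_S\bigl(\mu(\delta(S))-1\bigr)\le A,
\end{equation}
and each term of the sum is non-negative. Since $G$ is simple, every $S\subseteq V$ satisfies
\begin{equation}\label{iso}
\mu(\delta(S))\ge|S|\left(1-\frac{|S|}d\right).
\end{equation}

We split $\cL$ into three parts:
\begin{align*}
\cL_1&=\{S\in\cL:|S|\le2\sqrt d\},\\
\cL_2&=\{S\in\cL:|S|>2\sqrt d,\ \mu(\delta(S))>\sqrt d\},\\
\cL_3&=\{S\in\cL:|S|>2\sqrt d,\ \mu(\delta(S))\le\sqrt d\}.
\end{align*}
Let $\rho=\rho_1+\rho_2+\rho_3$ be the corresponding decomposition. Define a number $Q$ and functions $\beta,\ell$ on $E$ by
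$$Q=\sum_{S\in\cL_1}z_S(|S|-1),\qquad \beta(e)=2\sum_{S\in\cL_1:\,e\in E(S)}z_S,\qquad \ell=|g|+2\rho_1+2\rho_2+\beta.$$
For $S\in\cL_1$, \eqref{iso} gives $\mu(\delta(S))\ge2|S|/3$, and so $\mu(\delta(S))-1\ge(|S|-1)/2$. In particular, $\mu(\delta(S))\ge2$ for all $S\in\cL_1\cup\cL_2$. So \eqref{slack} gives $\av{\rho_1+\rho_2}\le2A$, and then
\begin{equation}\label{bounds}
Q\le2A,\qquad \sum_{S\in\cL_2}z_S\le\frac{2A}{\sqrt d},\qquad \av\beta\le\frac{2Q}{\sqrt d}\le\frac{4A}{\sqrt d},\qquad \av\ell\le7A.
\end{equation}

We have no such bound for $\rho_3$. Instead we show that it vanishes on most edges.

\begin{lemma}\label{narrow}
The set $F=\bigcup_{S\in\cL_3}\delta(S)$ satisfies $\mu(F)\le20n/\sqrt d$.
\end{lemma}
\begin{proof}
By \eqref{iso}, a set $S$ with $|S|\le d/2$ has $|S|\le2\mu(\delta(S))$. So all members of $\cL_3$ have more than $d/2$ vertices.

For $S,S'\in\cL_3$ write $S\sim S'$ if $|S\triangle S'|\le d/2$. In that case $S$ and $S'$ are nested. Also $\mu(\delta(S\triangle S'))\le2\sqrt d$, and hence $|S\triangle S'|\le4\sqrt d$. As $8\sqrt d\le d/2$, it follows that $\sim$ is an equivalence relation. Each class is a chain $S_1\subset\dots\subset S_r$. An edge in some $\delta(S_i)$ either lies in $\delta(S_1)$ or meets $S_r\setminus S_1$. So each class contributes at most $5\sqrt d$ to $\mu(F)$.

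Choose one set from each class and consider the forest that these sets form under inclusion. A set with at most one child has more than $d/2$ vertices that lie in no smaller chosen set. So there are at most $2n/d$ such sets. There are no more sets with two or more children than there are leaves. Hence there are at most $4n/d$ classes.
\end{proof}

An {\em anchor map} is a map $\sigma:V\to V$ such that $|\sigma(V)|\le n/\sqrt d$ and $e_v=\{v,\sigma(v)\}$ is an edge for every $v$. It {\em fits} a dual solution if
\begin{equation}\label{fit}
\sum_v\ell(e_v)\le140A\qquad\text{and}\qquad|\set{v:e_v\in F}|\le\frac{400n}{\sqrt d}.
\end{equation}
The next lemma allows us to treat the anchor map as fixed when we estimate probabilities.

\begin{lemma}\label{anchor}
Suppose that for each anchor map $\sigma$ we have an event $\cE_\sigma$ that holds w.v.h.p., uniformly in $\sigma$. Then w.v.h.p.\ every dual solution is fitted by some anchor map $\sigma$ for which $\cE_\sigma$ holds.
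\end{lemma}
\begin{proof}
Give the vertices independent uniform $[0,1]$ labels, independently of everything else. Let $\sigma(v)$ be the neighbor of $v$ with the smallest label. In expectation, $(n\log d)/d$ vertices have label at most $(\log d)/d$, and at most $n/d$ vertices have no such neighbor. So $\E{|\sigma(V)|}\le n(1+\log d)/d$, and $\sigma$ is an anchor map with probability $1-o(1)$.

Each $e_v$ is uniform among the edges at $v$. For any given dual solution, the two quantities in \eqref{fit} therefore have means $2\av\ell\le14A$ and $2\mu(F)\le40n/\sqrt d$. So with probability at least $4/5-o(1)$ over the labels, $\sigma$ is an anchor map that fits it.

On the other hand, consider the probability, over the labels only, that $\sigma$ is an anchor map and $\cE_\sigma$ fails. By Fubini's theorem and Markov's inequality, this is less than $1/2$ w.v.h.p. The lemma follows.
\end{proof}

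\subsection{Counting level sets}
A {\em tree function} on a finite set $U$ is a function on $U\times U$ of the same form as $g$ in \eqref{tree}, for any laminar family of subsets of $U$. Preimages of a laminar family form a laminar family. So the pullback of a tree function under any map $U'\to U$ is again a tree function.

Let $\sigma$ be an anchor map and let $I\subseteq V$. Let $U_I$ be the disjoint union of a copy of $I$ and a copy of $\sigma(V)$. Define $\sigma_I:V\to U_I$ by sending $v\in I$ to $v$ in the first part, and $v\notin I$ to $\sigma(v)$ in the second part. Let $\cZ(\sigma,k)$ be the family of all sets
$$\set{uv\in E:h(\sigma_I(u),\sigma_I(v))>s},$$
where $|I|\le k$, $h$ is a tree function on $U_I$ and $s\in\mathbb R$. This family does not depend on the weights.

We use a theorem of Warren \cite[Theorem 3]{War}: if $m\ge N$, then $m$ real polynomials of degree at most $D$ in $N$ variables realize at most $(4eDm/N)^N$ sign vectors with no zero entry. The passage from trees to polynomials below is the one that underlies the tropical description of tree metrics by Speyer and Sturmfels \cite{SS}.

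\begin{lemma}\label{count}
Let $k\ge n/\sqrt d$ be an integer and let $0<\tau\le1$. For every $Y\subseteq E$,
$$|\set{Z\cap Y:Z\in\cZ(\sigma,k)}|\le(44/\tau)^{9k}e^{\tau(|Y|+n)}.$$
In particular, if $k=O(n/\sqrt d)$ then $|\cZ(\sigma,k)|=e^{o(n)}$.
\end{lemma}
\begin{proof}
There are at most $\tau^{-k}(1+\tau)^n\le\tau^{-k}e^{\tau n}$ choices for $I$. Fix one and let $U=U_I\times\set{1,2}$, so that $|U|\le4k$. Order the ends of each edge $uv\in Y$, and associate with it the two distinct points $(\sigma_I(u),1)$ and $(\sigma_I(v),2)$ of $U$. We count the possible outcomes of the tests $h(p,q)>s$ on these pairs, where $h$ is a tree function on $U$. By increasing $s$ slightly we may assume that $s$ is not a value of $h$.

Write
$$h(p,q)=\hat y_p+\hat y_q-2\kappa(p,q),\qquad\text{where }\hat y_p=y_p+\sum_{S\ni p}z_S\text{ and }\kappa(p,q)=\sum_{S\ni p,q}z_S.$$
Add any missing singletons to the laminar family, with $z_S=0$. Give the members distinct positive numbers $c_S$, and let $\dep(S)=\sum_{S'\supsetneq S}z_{S'}$. For $\lambda>0$ put
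$$\alpha_p=\sum_{S\ni p}c_Se^{-\lambda\dep(S)},\qquad r_p=e^{\lambda(\hat y_p-s/2)}.$$
Let $p\ne q$. The sets containing both points cancel in $\alpha_p-\alpha_q$. The largest set containing $p$ but not $q$ has depth $\kappa(p,q)$, and so does the largest set containing $q$ but not $p$. Every other set containing just one of the two points has strictly greater depth. Hence, as $\lambda\to\infty$,
$$r_pr_q(\alpha_p-\alpha_q)^2=\exp\set{\lambda(h(p,q)-s)+O(1)}.$$
For large $\lambda$, the signs of $h(p,q)-s$ are therefore the signs of the polynomials $r_pr_q(\alpha_p-\alpha_q)^2-1$. These are $|Y|$ polynomials of degree four, which we regard as having $8k$ variables. Add $8k$ copies of the constant polynomial $1$. By Warren's theorem the number of outcomes is at most
$$(16e)^{8k}\left(1+\frac{|Y|}{8k}\right)^{8k}\le(44/\tau)^{8k}e^{\tau|Y|}.$$
This proves the first statement. For the second, take $Y=E$ and $\tau=d^{-2}$.
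\end{proof}

\subsection{Proof of Lemma \ref{upper}}
We need to know that large values of $g$ contribute little. The following lemma is proved in Section \ref{tailproof}.

\begin{lemma}\label{tail}
There is an absolute constant $B$ with the following property. For every $\e>0$ there is $L_1\geq 1$ such that w.v.h.p.\ every dual solution satisfies
$$A\le Bn\qquad\text{and}\qquad\av{(g-L_1)^+}\le\e n.$$
\end{lemma}

Fix $\e>0$. We show that $W\le(\phi_\theta+25\e)n$ w.v.h.p., where
$$L_2=L_1e^{147B/\e},\qquad \theta=\max\set{10,\ (3+2B+24L_2)/\e}.$$
Let $X$ be given by Lemma \ref{local} and let $k_0=\lceil n/\sqrt d\rceil$. Let $\cE_\sigma$ be the event that
\begin{equation}\label{Xgood}
\sum_ew(e)X_e\le\left(\phi_\theta+\frac3\theta\right)n\qquad\text{and}\qquad X(Z)\ge\mu(Z)-\frac{3n}\theta\ \text{ for all }Z\in\cZ(\sigma,k_0).
\end{equation}
By Lemma \ref{local}(d), Lemma \ref{conc} applies to $\sum_ew(e)X_e$ and to each $X(Z)$. We have $\E{X(Z)}\ge\mu(Z)-2n/\theta$, and by Lemma \ref{count} there are $e^{o(n)}$ sets $Z$. So $\cE_\sigma$ holds w.v.h.p., uniformly in $\sigma$.

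Take a dual solution of value $W$. By Lemmas \ref{anchor} and \ref{tail}, w.v.h.p.\ it satisfies the bounds of Lemma \ref{tail} and there is an anchor map $\sigma$ satisfying \eqref{fit} and \eqref{Xgood}. The rest of the argument is deterministic.

We first remove the sets in $\cL_1\cup\cL_2$. Let
$$f(v)=y_v+\sum_{S\in\cL_1:\,v\in S}z_S,\qquad \tg(uv)=f(u)+f(v)+\rho_3(u,v).$$
On edges we have $\tg=g+\beta-\rho_2$. Therefore $|\tg|\le\ell$ and $\tg\le g+\beta\le w+\beta$. Also, by \eqref{bounds},
\begin{equation}\label{step1}
\av{\tg}=\sum_vy_v+\sum_{S\in\cL_1}z_S|S|+\sum_{S\in\cL_3}z_S\mu(\delta(S))\ge W+Q-o(n).
\end{equation}

Next we decompose $\tg$. Put
$$a_v=\tg(e_v),\qquad b(uv)=-f(\sigma(u))-f(\sigma(v))+\rho_3(\sigma(u),\sigma(v)).$$
If $e_v\notin F$ then $v$ and $\sigma(v)$ lie in the same members of $\cL_3$, and $a_v=f(v)+f(\sigma(v))$. So
\begin{equation}\label{decomp}
\tg(uv)=a_u+a_v+b(uv)\qquad\text{whenever }e_u,e_v\notin F.
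\end{equation}
Every set $\set{e:b(e)>s}$ belongs to $\cZ(\sigma,k_0)$, with $I=\emptyset$. In particular $E$ does.

We now choose a level at which to truncate. Let $m(t)=|\set{v:|a_v|>t}|+\mu(\set{e:|\tg(e)|>t})$. By \eqref{bounds} and \eqref{fit},
$$\int_0^\infty m(t)\,dt=\sum_v|a_v|+\av{|\tg|}\le147Bn=\int_{L_1}^{L_2}\frac{\e n}{t}\,dt.$$
So there is $L\in[L_1,L_2]$ with $m(L)\le\e n/L$. Let $V_0=\set{v:|a_v|>L\text{ or }e_v\in F}$. For large $d$, \eqref{fit} gives
\begin{equation}\label{V0}
|V_0|+\mu(\set{e:|\tg(e)|>L})\le\frac{2\e n}{L}.
\end{equation}
Write $[x]_L$ for the point of $[-L,L]$ nearest to $x$, and put
$$\psi(uv)=[a_u]_L+[a_v]_L+[b(uv)]_{3L}.$$
Thus $|\psi|\le5L$. We make three comparisons.

First, if $e$ does not meet $V_0$ and $|\tg(e)|\le L$, then \eqref{decomp} gives $|b(e)|\le3L$ and $\psi(e)=\tg(e)$. By \eqref{V0} the remaining edges have $\mu$-measure at most $2\e n/L$, and on them $\tg-\psi\le(\tg-L)^++6L$. Hence
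\begin{equation}\label{step2}
\av{\tg}-\av\psi\le\av{(g-L_1)^+}+\av\beta+12\e n\le13\e n+o(n).
\end{equation}

Second, we have $[b]_{3L}=-3L+\int_{-3L}^{3L}\one_{\set{b>s}}\,ds$ and $X(E)\le\mu(E)$. So \eqref{Xgood} gives
\begin{align}
\av\psi-\sum_eX_e\psi(e)&\le\sum_v[a_v]_L(1-X(v))+\int_{-3L}^{3L}\bigl(\mu(\set{b>s})-X(\set{b>s})\bigr)\,ds\notag\\
&\le L(n-2X(E))+\frac{18Ln}{\theta}\le\frac{24L_2n}{\theta}.\label{step3}
\end{align}

Third, suppose that $e$ does not meet $V_0$. If $b(e)\ge-3L$ then $\psi(e)\le\tg(e)$ by \eqref{decomp}, and otherwise $\psi(e)<0$. In both cases $\psi(e)\le w(e)+\beta(e)$. The edges that meet $V_0$ have total $X$-weight at most $|V_0|$. So by \eqref{Xgood}, \eqref{V0} and Lemma \ref{local}(a),
\begin{align}
\sum_eX_e\psi(e)&\le\sum_eX_ew(e)+2\sum_{S\in\cL_1}z_SX(E(S))+5L|V_0|\notag\\
&\le\left(\phi_\theta+\frac3\theta\right)n+\left(1+\frac1\theta\right)Q+10\e n.\label{step4}
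\end{align}

Combining \eqref{step1}, \eqref{step2}, \eqref{step3} and \eqref{step4}, and using $Q\le2Bn$, we obtain
$$W\le\left(\phi_\theta+23\e+\frac{3+2B+24L_2}{\theta}+o(1)\right)n\le(\phi_\theta+25\e)n.$$
As $\e$ was arbitrary, this proves Lemma \ref{upper}.\qed

\subsection{Proof of Lemma \ref{tail}}\label{tailproof}
We will show that there is an absolute constant $c_0$ such that, for any fixed $B\ge1$ and any fixed power of two $L\ge2$, w.v.h.p.
\begin{equation}\label{claim}
\text{every dual solution with $A\le Bn$ satisfies }\av{(g-3L)^+}\le c_0Bn\frac{\log L}{L}.
\end{equation}

This implies the lemma. Indeed, choose a power of two $L_0\geq 2$ with $c_0(\log L_0)/L_0\le1/4$, and let $B=3L_0$. By \eqref{claim}, a dual solution with $A=Bn$ would satisfy $A\le3L_0\mu(E)+Bn/4=3Bn/4$, which is absurd. Since dual solutions can be scaled down, w.v.h.p.\ they all have $A<Bn$. Now apply \eqref{claim} again, with this $B$ and with $L$ large in terms of $\e$, and put $L_1=3L$.

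To prove \eqref{claim}, let $t_*$ be the power of two in $[2d,4d)$. The variable $t$ will range over the powers of two in $[L,t_*]$. Put
$$k_t=\left\lceil400\left(\frac{Bn}{t}+\frac{n}{\sqrt d}\right)\right\rceil.$$
Consider a dual solution with $A\le Bn$ and an anchor map $\sigma$ that fits it. For a given $t$ let
$$I=\set{v:\ell(e_v)>t/2\text{ or }e_v\in F}.$$
Then $|I|\le k_t$ by \eqref{fit}. Define a tree function $h$ on $U_I$ by pulling back $\rho$ under the natural map $U_I\to V$, and using the vertex terms $y_v$ on the copy of $I$ and $-y_v$ on the copy of $\sigma(V)$. For $v\notin I$ we have $\rho_3(e_v)=0$, and so
$$|y_v+y_{\sigma(v)}|+\rho(v,\sigma(v))\le|g(e_v)|+2\rho(e_v)\le\ell(e_v)\le t/2.$$
By the triangle inequality, $|g(uv)-h(\sigma_I(u),\sigma_I(v))|\le t$ for every edge $uv$. So the set
$$Z_t=\set{uv\in E:h(\sigma_I(u),\sigma_I(v))>2t}$$
satisfies
\begin{equation}\label{sandwich}
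Z_t\in\cZ(\sigma,k_t),\qquad\set{e:g(e)>3t}\subseteq Z_t\subseteq\set{e:w(e)>t}.
\end{equation}
It follows that
\begin{equation}\label{layers}
\av{(g-3L)^+}\le\sum_{t<t_*}3t\,\mu(Z_t)+\frac1d\sum_{e\in Z_{t_*}}w(e).
\end{equation}
By Lemma \ref{anchor}, it is enough to fix $\sigma$ and to bound the right side of \eqref{layers} w.v.h.p., simultaneously for all choices of sets $Z_t\in\cZ(\sigma,k_t)$ on which $w>t$.

We begin with the last term. As $t_*\ge2d$, we have $\E{\one_{\set{w(e)>t_*}}e^{w(e)/(2d)}}=2e^{-t_*/(2d)}<1$. So for any fixed $Z\subseteq E$,
$$\Pr\left(w>t_*\text{ on }Z\text{ and }\frac1d\sum_{e\in Z}w(e)\ge\frac nL\right)\le e^{-n/(2L)}.$$
By Lemma \ref{count}, $|\cZ(\sigma,k_{t_*})|=e^{o(n)}$. Hence w.v.h.p.\ the last term of \eqref{layers} is at most $n/L$.

For the other terms, realize the weights as the first points of independent Poisson processes of rate $1/d$ on $(0,\infty)$, one for each edge. For $t<t_*$ let $P_t$ be the set of edges whose process has a point in $(t/2,t]$. The sets $P_t$ are independent. Each edge lies in $P_t$ independently with probability
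$$q_t=1-e^{-t/(2d)}\in\left[\frac t{4d},\frac t{2d}\right].$$
Let
$$R_t=\max\set{q_t|Z|:Z\in\cZ(\sigma,k_t),\ Z\cap P_t=\emptyset}.$$
The variables $R_t$ are independent, and $t\,\mu(Z_t)\le4R_t$ by \eqref{sandwich}.

We bound $R_t$ by the double sampling method of Vapnik and Chervonenkis \cite{VC}, in the form used by Haussler and Welzl \cite{HW}. Let $P_t'$ be an independent copy of $P_t$ and let $Y=P_t\cup P_t'$. For $r\ge8$,
\begin{equation}\label{double}
\Pr(R_t\ge r)\le2\cdot2^{-r/2}\,\E{|\set{Z\cap Y:Z\in\cZ(\sigma,k_t)}|}\le2^{1-r/2}(44t^2)^{9k_t}e^{2n/t}.
\end{equation}
{\bf Explanation:} {\em Given $P_t$ and a set $Z$ that witnesses $R_t\ge r$, Chebyshev's inequality shows that $|Z\cap P_t'|\ge r/2$ with probability at least $1/2$. In that case $Z\cap Y$ has at least $r/2$ edges and misses $P_t$. Now condition on $Y$ instead. Its edges lie in $P_t$ independently, each with probability at least $1/2$. So any one set $Z\cap Y$ with at least $r/2$ edges misses $P_t$ with probability at most $2^{-r/2}$. This gives the first inequality. The second is Lemma \ref{count} with $\tau=t^{-2}$, since $|Y|$ is binomial with mean at most $tn/2$ and so $\E{e^{\tau|Y|}}\le e^{\tau tn}$.}

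\medskip
As $k_t\ge n/t$, \eqref{double} shows that there is an absolute constant $c_1$ such that, with $b_t=c_1k_t\log t$,
$$\Pr(R_t\ge b_t+s)\le2^{-s/2}\qquad\text{for all }s\ge0.$$
Hence $\E{e^{(R_t-b_t)^+/4}}\le4$. There are at most $\log_2(2d)$ values $t<t_*$, and so by independence
$$\Pr\left(\sum_{t<t_*}(R_t-b_t)\ge\frac nL\right)\le4d^2e^{-n/(4L)}\le4n^2e^{-n/(4L)}.$$
Finally, for an absolute constant $c_2$,
$$\sum_{t<t_*}b_t\le c_2\left(Bn\frac{\log L}{L}+\frac{n(\log d)^2}{\sqrt d}\right).$$
Thus w.v.h.p.\ the right side of \eqref{layers} is at most $12c_2Bn(\log L)/L+13n/L+o(n)$. This proves \eqref{claim}, and with it Lemma \ref{tail} and Theorem \ref{th1}.\qed

\section{Proof of Theorem \ref{th2}}\label{sec2}
\subsection{Outline of the proof}
The lower bound comes from a coupling with the complete graph. For the upper bound we cover the vertices of low degree by $o(1/p)$ edges of an arbitrary perfect matching, chosen without looking at the costs. The rest of $G$ contains a spanning $d$-graph with $d$ close to $np$, and Theorem \ref{th1} applies to it. Because Theorem \ref{th1} is uniform, we need to know nothing about the distribution of this subgraph.

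\subsection{Proof details}
Fix $0<\e\le1/40$. Let $K$ be $K_{n,n}$ or $K_n$ as appropriate, and give infinite cost to the edges of $K$ that are missing from $G$. An edge of $K$ then has cost at most $x$ with probability $p(1-e^{-x})\le1-e^{-px}$. So there is a coupling in which $pC(G)\ge C(K)$. Applying \eqref{both} to $K$, we get $\Pr(pC(G)\le\xi-\e)\le e^{-2cn}$ for some $c=c(\e)>0$ and all large $n$. By Markov's inequality, w.h.p.
\begin{equation}\label{rlower}
\Pr(pC(G)\le\xi-\e\mid G)\le e^{-cn}.
\end{equation}
This gives the lower bound in Theorem \ref{th2}.

For the upper bound we treat the two models together. In the bipartite case let $V_1,V_2$ be the two sides, orient every edge from $V_1$ to $V_2$, and put $q=p$. In the other case let $V_1=V_2=V(G)$, orient the edges by independent fair coins, and put $q=p/2$. Let $D=nq$, so that $D\to\infty$. For $S\subseteq V_1$ and $T\subseteq V_2$ let $e(S,T)$ count the arcs from $S$ to $T$. This is a sum of independent indicators, one for each unordered pair of vertices, and its mean is $q(|S||T|-|S\cap T|)$.

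Call a vertex {\em low} if it lies in $V_1$ and has out-degree less than $(1-\e)D$, or lies in $V_2$ and has in-degree less than $(1-\e)D$. Let $\alpha=\e/4$ and $\gamma=\alpha/e^2$.

\begin{lemma}\label{typical}
The following hold w.h.p.
\begin{itemize}
\item[(a)] There are at most $ne^{-\e^2D/4}$ low vertices.
\item[(b)] Every set $S$ of at most $\gamma n$ vertices spans at most $\alpha D|S|$ edges.
\item[(c)] $e(S,T)=(1+o(1))q|S||T|$, uniformly over $S\subseteq V_1$, $T\subseteq V_2$ with $|S|,|T|\ge\gamma n/2$.
\end{itemize}
\end{lemma}
\begin{proof}
We use the Chernoff bounds. The expected number of low vertices is at most $2ne^{-\e^2D/3}$, and (a) follows from Markov's inequality. Since $p\le2D/n$, the probability that (b) fails is at most
$$\sum_{1\le s\le\gamma n}\binom{2n}{s}\left(\frac{es^2p}{2\alpha Ds}\right)^{\alpha Ds}
\le\sum_{1\le s\le\gamma n}\left(\frac{2en}{s}\left(\frac{es}{\alpha n}\right)^{\alpha D}\right)^s
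\le\sum_{s\ge1}\left(\frac{2e^{3-\alpha D}}{\alpha}\right)^s=o(1).$$
In (c) there are at most $4^n$ pairs $S,T$. For each of them, a relative deviation of $D^{-1/3}$ from the mean has probability $e^{-\Omega(nD^{1/3})}$.
\end{proof}

\begin{lemma}\label{factor}
Suppose that $n$ is large, that the conclusions of Lemma \ref{typical} hold, and that $G$ has a perfect matching $M$. Let $j$ be the number of low vertices. Then there is a set $U$ of at most $4j$ vertices, which is a union of edges of $M$, such that $G-U$ contains a spanning $d$-graph $G'$ with $d=(1-3\e+o(1))np$.
\end{lemma}
\begin{proof}
Initially let $U$ consist of the low vertices and their partners in $M$. While some vertex outside $U$ has more than $\e D$ neighbors in $U$, add it and its partner to $U$. If $j=0$ then $U$ stays empty. If $j\ge1$ and the process makes $j$ steps, then at that point $|U|\le4j\le\gamma n$ and $U$ spans more than $\e Dj\ge\alpha D|U|$ edges. This contradicts (b). So the process ends with $|U|\le4j$.

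The sets $V_i'=V_i\setminus U$ have a common size $n'=(1-o(1))n$. In $G-U$, the out-degrees on $V_1'$ and the in-degrees on $V_2'$ are at least $(1-2\e)D$. Let $r=\lfloor(1-3\e)D\rfloor$. We look for a set of arcs of $G-U$ in which all these degrees equal $r$. By the max-flow min-cut theorem, such a set exists provided that
\begin{equation}\label{cut}
e(S,T)\ge r(|S|+|T|-n')\qquad\text{for all }S\subseteq V_1',\ T\subseteq V_2'.
\end{equation}
We may assume that $|S|+|T|>n'$ and, by symmetry, that $|S|\le|T|$. Then $|V_2'\setminus T|<|S|$. If $|S|\le\gamma n/2$ we apply (b) to $S\cup(V_2'\setminus T)$ and get
$$e(S,T)\ge(1-2\e)D|S|-2\alpha D|S|\ge r|S|,$$
which implies \eqref{cut}. If $|S|>\gamma n/2$ then \eqref{cut} follows from (c), because $|S||T|\ge n'(|S|+|T|-n')$.

Let $G'$ be the undirected graph formed by these arcs. In the bipartite case it is $r$-regular and bipartite, and we are done.

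In the other case $G'$ has even order and is regular of degree $d=2r\ge0.9np$. By (b) and (c), any set $S$ with $|S|\le n/2$ spans at most $0.3np|S|\le d|S|/3$ edges of $G$. So if $S\subseteq V(G')$ and $3\le|S|\le n/2$, then at least $d|S|/3\ge d$ edges of $G'$ leave $S$. Single vertices have degree $d$, and the complement of an odd set is odd. Hence $G'$ is a $d$-graph.
\end{proof}

The edges of $M$ inside $U$, together with an optimal perfect matching of $G'$, form a perfect matching of $G$. We have $j=o(n/D)=o(1/p)$, and $M$, $U$ and $G'$ do not depend on the costs. So Theorem \ref{th1} gives
$$\E{C(G)\mid G}\le2j+(1+o(1))\frac{\pi^2|V(G')|}{12d}\le\frac{\xi+o(1)}{(1-3\e)p}.$$
Letting $\e$ tend to zero slowly completes the proof of Theorem \ref{th2}.\qed

\section{Proof of Theorem \ref{th3}}
Part (a) is \eqref{both}, divided by $d$ and with $\e/3$ in place of $\e$.

For (b), suppose first that $np-\log n\to\infty$. It follows from \eqref{rlower} that $\E{(\xi-pC(G))^+\mid G}=o(1)$ w.h.p. Together with Theorem \ref{th2}, this shows that w.h.p.
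$$\E{\,|pC(G)-\xi|\ \big|\ G}=\E{pC(G)-\xi\mid G}+2\,\E{(\xi-pC(G))^+\mid G}=o(1).$$
So $pC(G)\to\xi$ in probability.

Now suppose that $np/\log n\to\infty$. We may assume that $\e\le1$. Carry out the construction of Section \ref{sec2} with $\e/40$ in place of $\e$. By Lemma \ref{typical}(a), w.h.p.\ there are no low vertices. Then $U=\emptyset$ and $C(G)\le C(G')$. Part (a), applied to $G'$ with $\e/10$ in place of $\e$, bounds the upper tail, and \eqref{rlower} bounds the lower tail.\qed

\section{Final remarks}\label{final}
Theorem \ref{th1} does not extend to all regular graphs that have a perfect matching. For odd $d$, delete a matching of $(d-1)/2$ edges from $K_{d+1}$ and join a new vertex to their ends. Take two copies of this graph and join the two new vertices. The result is $d$-regular with $n=2d+4$. It has perfect matchings, and they all use the bridge. So its expected cost is at least $1+2\E{C(K_{d+1})}=1+\pi^2/6+o(1)$, whereas $\pi^2n/(12d)\to\pi^2/6$.

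On the other hand, the estimate in Theorem \ref{th1} survives the addition of any $o(nd)$ edges to a $d$-graph. Such edges cannot increase $W$. Each of them lies in $H$ with probability at most $2\theta/d$, and then lowers $\Phi^*$ by at most $2\theta$. So $\E{\Phi^*}$ changes by $o(n)$, and the lower bound still follows from \eqref{both}. In particular the result of \cite{F20} holds without pseudo-randomness, as was conjectured there.

We have not tried to estimate the rate of convergence. The relative error for $K_{d,d}$ is of order $1/d$, and it would be interesting to know whether it is $O(1/d)$ for every $d$-graph.

\begin{thebibliography}{99}
\bibitem{A92} D. Aldous, Asymptotics in the random assignment problem, {\em Probab. Theory Related Fields} 93 (1992), 507--534.
\bibitem{A01} D. Aldous, The $\zeta(2)$ limit in the random assignment problem, {\em Random Structures Algorithms} 18 (2001), 381--418.
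\bibitem{BFM} A. Beveridge, A. Frieze and C. McDiarmid, Random minimum length spanning trees in regular graphs, {\em Combinatorica} 18 (1998), 311--333.
\bibitem{CCPS} W. Cook, W. Cunningham, W. Pulleyblank and A. Schrijver, {\em Combinatorial Optimization}, Wiley, 1998.
\bibitem{CFR} C. Cooper, A. Frieze and B. Reed, Random regular graphs of non-constant degree: connectivity and Hamiltonicity, {\em Combin. Probab. Comput.} 11 (2002), 249--261.
\bibitem{DFM} M. Dyer, A. Frieze and C. McDiarmid, On linear programs with random costs, {\em Math. Programming} 35 (1986), 3--16.
\bibitem{Edm} J. Edmonds, Maximum matching and a polyhedron with 0,1-vertices, {\em J. Res. Nat. Bur. Standards} 69B (1965), 125--130.
\bibitem{ELMP1} N. Enriquez, M. Liu, L. M\'enard and V. Perchet, Optimal unimodular matching, arXiv:2407.03141.
\bibitem{ELMP2} N. Enriquez, M. Liu, L. M\'enard and V. Perchet, Optimal matching under size priority, arXiv:2601.20502.
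\bibitem{ER64} P. Erd\H{o}s and A. R\'enyi, On random matrices, {\em Publ. Math. Inst. Hungar. Acad. Sci.} 8 (1964), 455--461.
\bibitem{ER66} P. Erd\H{o}s and A. R\'enyi, On the existence of a factor of degree one of a connected random graph, {\em Acta Math. Acad. Sci. Hungar.} 17 (1966), 359--368.
\bibitem{F85} A. Frieze, On the value of a random minimum spanning tree problem, {\em Discrete Appl. Math.} 10 (1985), 47--56.
\bibitem{F20} A. Frieze, The effect of adding randomly weighted edges, arXiv:2004.12986.
\bibitem{FJ} A. Frieze and T. Johansson, Minimum-cost matching in a random graph with random costs, arXiv:1504.00312.
\bibitem{HW} D. Haussler and E. Welzl, $\e$-nets and simplex range queries, {\em Discrete Comput. Geom.} 2 (1987), 127--151.
\bibitem{Karp} R. Karp, An upper bound on the expected cost of an optimal assignment, in {\em Discrete Algorithms and Complexity}, Academic Press, 1987, 1--4.
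\bibitem{KMW} F. Kuhn, T. Moscibroda and R. Wattenhofer, The price of being near-sighted, {\em Proc. 17th SODA} (2006), 980--989.
\bibitem{LS} W.-K. Lam and A. Sen, Correlation decay for maximum weight matchings on sparse graphs, arXiv:2511.18861.
\bibitem{LW} S. Linusson and J. W\"astlund, A proof of Parisi's conjecture on the random assignment problem, {\em Probab. Theory Related Fields} 128 (2004), 419--440.
\bibitem{MP} M. M\'ezard and G. Parisi, Replicas and optimization, {\em J. Physique Lett.} 46 (1985), 771--778.
\bibitem{Mor} G. Mordant, A central limit theorem for the random assignment problem, arXiv:2608.05123.
\bibitem{NPS} C. Nair, B. Prabhakar and M. Sharma, Proofs of the Parisi and Coppersmith--Sorkin random assignment conjectures, {\em Random Structures Algorithms} 27 (2005), 413--444.
\bibitem{NO} H. Nguyen and K. Onak, Constant-time approximation algorithms via local improvements, {\em Proc. 49th FOCS} (2008), 327--336.
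\bibitem{Sey} P. Seymour, On multi-colourings of cubic graphs, and conjectures of Fulkerson and Tutte, {\em Proc. London Math. Soc.} 38 (1979), 423--460.
\bibitem{SS} D. Speyer and B. Sturmfels, The tropical Grassmannian, {\em Adv. Geom.} 4 (2004), 389--411.
\bibitem{VC} V. Vapnik and A. Chervonenkis, On the uniform convergence of relative frequencies of events to their probabilities, {\em Theory Probab. Appl.} 16 (1971), 264--280.
\bibitem{Wal} D. Walkup, On the expected value of a random assignment problem, {\em SIAM J. Comput.} 8 (1979), 440--442.
\bibitem{War} H. Warren, Lower bounds for approximation by nonlinear manifolds, {\em Trans. Amer. Math. Soc.} 133 (1968), 167--178.
\bibitem{W08} J. W\"astlund, Random matching problems on the complete graph, {\em Electron. Commun. Probab.} 13 (2008), 258--265.
\bibitem{W12} J. W\"astlund, Replica symmetry of the minimum matching, {\em Ann. of Math.} 175 (2012), 1061--1091.
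\bibitem{W26} J. W\"astlund, Moment generating functions in combinatorial optimization: Bipartite matching, arXiv:2602.07563.
\end{thebibliography}

\end{document}
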